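# The Galois groupoid of the isomonodromy equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boalch proved that the Jimbo–Miwa–Ueno isomonodromy equations preserve a symplectic form. We prove that they preserve nothing else: in every rank, for all pole orders and all exponents, their Galois groupoid is the full symplectic pseudogroup. Among the nontrivial systems, the only exception is the known Picard case of Painlevé VI. The same result holds for the nonabelian Gauss–Manin connection of any non-isotrivial family of curves of genus at least two. Consequently the general solution cannot be obtained from linear equations, abelian functions and nonlinear equations of lower order.

## 1. Introduction

### 1.1. Statements

A *symplectic system* is a smooth morphism $M\to T$ of smooth irreducible complex varieties, with irreducible fibres of dimension $2g\ge2$, an algebraic symplectic form $\omega$ on the fibres, and a flat algebraic Ehresmann connection preserving $\omega$. We freely pass to dense open subsets.

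Let $R_k\to M$ be the bundle of $k$-jets of symplectic charts $(\mathbb C^{2g},0)\to M_t$, with $R_0=M$. It is a principal bundle under the group $G_k$ of $k$-jets of symplectomorphisms of $(\mathbb C^{2g},0)$. The connection lifts to $R_k$.

**Definition.** The system is *maximal* if, for every $k$, every rational first integral on $R_k$ is constant.

Malgrange's Galois groupoid consists of the jets preserving all rational differential invariants [M, CD]. So maximality says that, transversally to the leaves, it is the whole symplectic pseudogroup.

Fix $n\ge2$, pole orders $k_1,\dots,k_m\ge1$, and diagonal matrices $\Lambda_i$ with $\sum\operatorname{tr}\Lambda_i=0$. Let $T$ parametrise distinct points $c_i\in\mathbb C$ and diagonal polynomials $Q_i$ of degree $k_i-1$ in $(z-c_i)^{-1}$. Each $Q_i$ has no constant term, and has distinct leading entries if $k_i\ge2$.

Let $M_t$ be the moduli space of rank $n$ systems $\Psi'=\mathcal A(z)\Psi$ on $\mathbb P^1$ with poles only at the $c_i$, whose polar parts are conjugate under $GL_n(\mathbb C[[z-c_i]])$ to $Q_i'+\Lambda_i/(z-c_i)$. We work on the open subset where the spectral curve is smooth. It is irreducible (§4.1), of dimension $2g$, where
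$$g=\tfrac12(n-1)\bigl(n(d-2)-2\bigr),\qquad d=\textstyle\sum k_i .$$
The equations of Jimbo, Miwa and Ueno [JMU] have the form
$$\dot{\mathcal A}=\Omega'+[\Omega,\mathcal A],\tag{1}$$
with $\Omega$ rational in $(z,t,\mathcal A)$. By Boalch [Bo, Proposition 2.1 and Theorem 7.3] they define a symplectic system, which we call the JMU system.

At a simple pole one usually assumes that the entries of $\Lambda_i$ are distinct modulo $\mathbb Z$. We allow any $\Lambda_i$, taking the regular conjugacy class with these eigenvalues. Equation (1) and the invariance of $\omega$ extend by continuity.

**Theorem A.** *Suppose $g\ge1$ and $(n;k_1,\dots,k_m)$ is not, up to order, $(n;1,1,1)$, $(2;1,1,1,1)$ or $(3;2,1)$. Then the JMU system is maximal for every choice of the $\Lambda_i$.*

*If all poles are simple, it remains maximal over any irreducible subvariety of $T$ along which the configuration of poles is nonconstant modulo Möbius transformations.*

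The first excluded case has no nontrivial deformations. The other two are the two standard Lax forms of Painlevé VI [H]. That equation is maximal except at Picard's parameters and their Okamoto transforms, where it is transversally affine [CL, C2]. So Theorem A completes the determination of the groupoid for the whole JMU family.

**Theorem B.** *Let $X\to T$ be a non-isotrivial family of smooth projective curves of genus at least $2$, and let $n\ge2$. The isomonodromy connection on the relative moduli space of irreducible flat $SL_n$-connections is maximal.*

Put $K=\mathbb C(T)$. A solution $x$ with values in a differential extension of $K$ is *generic* if $\operatorname{trdeg}K(x)/K=2g$. For a maximal system, the solution through a very general initial point is generic [Bon].

**Theorem C.** *Let $x$ be a generic solution of a maximal system, and let $K'\supset K$ be a differential field lying in a common differential field with $x$.*

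1. *The transcendence degree of $K'(x)/K'$ is $0$ or $2g$.*
2. *It is $2g$ if $K'$ is reached from $K$ by finitely many differential extensions, each either strongly normal or of transcendence degree less than $2g$.*
3. *Generic solutions that are pairwise algebraically independent over $K$ are algebraically independent over $K$.*

Strongly normal extensions include those given by quadratures, linear differential equations and abelian functions. So (2) is a strong form of irreducibility in the sense of Painlevé, Nishioka and Umemura. It applies, for example, to all Garnier systems in at least two variables. It also applies to the rank $n\ge3$ Schlesinger system with four poles, an ordinary differential equation of order $2(n-1)^2$ with the Painlevé property.

### 1.2. Earlier results

Irreducibility of the six Painlevé equations is due to Nishioka [N], Umemura [U] and their successors; see [EN] for the history. Nagloo and Pillay [NP] proved statement (3) for Painlevé equations with generic parameters. Eagles and Nagloo [EN] classified all algebraic relations in the second Painlevé family.

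The Galois groupoid was computed:

- for $P_{\rm I}$ by Casale [C1];
- for $P_{\rm VI}$ by Cantat–Loray [CL] and Casale [C2];
- for $P_{\rm II}$ with parameter zero by Casale–Weil [CW];
- for all Painlevé equations with very general parameters by Casale–Davy [CD].

All of these have $g=1$. In higher order there are Liouville non-integrability results for particular equations, such as [CG]. To my knowledge, neither the groupoid nor Theorem C was known for any of the systems above with $g\ge2$. For $g=1$, Theorem A removes the genericity assumption for $P_{\rm II}$, $P_{\rm IV}$, $P_{\rm III}$ with $\gamma\delta\ne0$, and $P_{\rm V}$ with $\delta\ne0$.

We do not treat ramified poles, which lie outside the JMU family, and we do not classify special solutions.

### 1.3. Method

We introduce a parameter $\hbar$, so that the system degenerates to a Hitchin system. The formal WKB periods of Voros [V] give $2g$ formal first integrals; compare [I] for $P_{\rm I}$. Together with the monodromy of spectral curves, they show that the only possible invariant beyond $\omega$ is the affine structure that they define. The alternative between an affine and a maximal groupoid goes back to Cartan and is also used in [C1, CL].

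We then show that this affine structure is never rational. Near a nodal spectral curve, its most singular part satisfies a difference equation of Gamma type, which has no rational solution.

## 2. Reduction to second order

Put $F=\mathbb C(M)$. The horizontal lifts of coordinate vector fields on $T$ make $F$ a differential field. The Lie derivative makes $\mathcal T^*=\Omega^1_{F/K}$ a differential module.

**Lemma 2.1.** *A symplectic system is maximal if:*

1. *the constants of $F$ are $\mathbb C$;*
2. *every $\operatorname{Sym}^j\mathcal T^*$ is an irreducible differential module;*
3. *the fibres carry no invariant rational torsion-free affine connection.*

*Proof.* By (1), Picard–Vessiot theory applies to $R_k$ over $F$. It gives subgroups $\mathrm{Gal}_k\subset G_k$, the Galois groups of the higher variational equations, with $\mathrm{Gal}_{k+1}$ mapping onto $\mathrm{Gal}_k$. Maximality means $\mathrm{Gal}_k=G_k$ for all $k$. The Lie algebra of $G_k$ is $\operatorname{Sym}^2\oplus\dots\oplus\operatorname{Sym}^{k+1}$ with the truncated Poisson bracket.

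By (2), $\mathrm{Gal}_1$ has irreducible representations of unbounded dimension, so it is infinite. Its Lie algebra is then a nonzero invariant subspace of $\mathfrak{sp}_{2g}=\operatorname{Sym}^2$. Hence $\mathrm{Gal}_1=Sp_{2g}$.

The intersection of $\mathrm{Gal}_2$ with $\operatorname{Sym}^3\subset G_2$ is therefore zero or everything. If it is zero, $\mathrm{Gal}_2$ is a Levi subgroup, hence conjugate to $Sp_{2g}$. Then $R_2/Sp_{2g}$ has an invariant rational section. Such a section is a torsion-free symplectic connection, contradicting (3). So $\mathrm{Gal}_2=G_2$.

Finally $\{\operatorname{Sym}^3,\operatorname{Sym}^j\}=\operatorname{Sym}^{j+1}$, so $\operatorname{Sym}^3$ is the abelianisation of the unipotent radical of $G_k$. A closed subgroup of $G_k$ mapping onto $G_2$ is therefore all of $G_k$. ∎

## 3. A semiclassical criterion

Suppose we are given the following data.

- A smooth morphism $\mathcal M\to T\times\mathbb A^1_\hbar$, with an isomorphism between the part $\hbar\ne0$ and $M\times\mathbb G_m$ which preserves $\hbar$ and the fibres. The divisor $M_0=\{\hbar=0\}$ is assumed irreducible.
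- A map $h$ over $T$ from a dense open subset of $M_0$ to a variety $S$ of relative dimension $g$ over $T$. Its fibres are dense open subsets of torsors under a polarised family of $g$-dimensional abelian varieties.

Let $H$ be the local system of rational first homology groups of these abelian varieties. Let $\Gamma\subset Sp(H)$ be its monodromy group, and $\mathcal H$ the dual algebraic de Rham bundle.

Choose étale coordinates $(t,\zeta,\hbar)$ on $\mathcal M$ at the generic point of $M_0$. Taylor expansion embeds $\mathbb C(\mathcal M)=F(\hbar)$ in $\mathbb C(M_0)((\hbar))$. Differentials are always taken at fixed $\hbar$.

We suppose that locally on $M_0$ there are formal series with holomorphic coefficients
$$V_\gamma=a_\gamma+\hbar\,\theta_\gamma+\cdots\qquad(\gamma\in H)$$
with the five properties below. Here $(A_i,B_i)$ is a symplectic basis of $H$, and $a_A$ denotes the vector $(a_{A_i})$.

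**(H1)** The $V_\gamma$ are constant along the leaves. Moreover $dV_\gamma=\sum_k\hbar^k\langle\gamma,\eta_k\rangle$, where the $\eta_k$ are algebraic $h^*\mathcal H$-valued one-forms on a fixed dense open subset of $M_0$.

**(H2)** The $a_\gamma$ are functions on $S$, and $(t,a_A)$ are local coordinates on $S$. Write
$$da_B=\tau\,da_A+\textstyle\sum_j\kappa_j\,dt_j .$$
On a general fibre of $h$, the $g$ forms $d\theta_B-\tau\,d\theta_A$ are a basis of the translation-invariant one-forms. The $2g$ forms $d\theta_A,d\theta_B$ are linearly independent modulo differentials of rational functions on that fibre.

**(H3)** Some $\kappa_j$ is not identically zero.

**(H4)** $\Gamma$ is Zariski dense in $Sp(H)$.

**(H5)** For every dense Zariski open $U\subset M_0$ there is a germ of meromorphic map $\phi(s,\hbar)$ from $(\mathbb C^2,0)$ to $\mathcal M$, lying over $(t,\hbar)$ for a fixed $t$, with the following properties. It is holomorphic at $(s,0)$, with $\phi(s,0)\in U$, for small $s\neq0$. And if
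$$W=\sum_i\bigl(\partial_sV_{A_i}\,\partial_s^2V_{B_i}-\partial_sV_{B_i}\,\partial_s^2V_{A_i}\bigr)$$
along $\phi$, then no series $c(\hbar)W$ with $c\in\mathbb C((\hbar))^\times$ is the $\hbar$-expansion of a meromorphic germ at $(0,0)$.

**Theorem 3.1.** *Under (H1)–(H5), the system is maximal.*

*Proof.* **Step 1: the horizontal vector fields.** By (H2), the forms
$$dt,\qquad dV_A,\qquad \hbar^{-1}\Bigl(dV_B-\tau\,dV_A-\sum\kappa_j\,dt_j\Bigr)$$
reduce modulo $\hbar$ to the coframe $dt,\ da_A,\ d\theta_B-\tau\,d\theta_A$ of $M_0$. The horizontal lift $D_j$ of $\partial/\partial t_j$ kills every $V_\gamma$. Hence
$$D_j=\hbar^{-1}\xi_j+D_j^0+O(\hbar),$$
where $\xi_j$ is tangent to the fibres of $h$, and
$$(d\theta_B-\tau\,d\theta_A)(\xi_j)=-\kappa_j,\qquad D_j^0t_i=\delta_{ij},\qquad D_j^0a_A=-\xi_j\theta_A .$$
So $\xi_j$ is translation invariant on each fibre. By (H3) we may assume $\xi_1\ne0$.

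By (H4), a very general abelian variety in the family is simple. On such a fibre, every rational function killed by $\xi_1$ is constant.

**Step 2: constants.** Let $\mathcal E$ be the field generated over $\mathbb C(M_0)$ by the periods of rational sections of $\mathcal H$. It is stable under differentiation, and its elements are rational along the fibres of $h$. We claim that the constants of $\hat{\mathcal E}=\mathcal E((\hbar))$ for the $D_j$ are $\mathbb C((\hbar))$.

Let $f=f_0+\hbar f_1+\cdots$ be such a constant. Then $\xi_1f_0=0$, so $f_0$ is a function of $(t,a_A)$. On a very general fibre consider the closed rational form
$$\varrho=df_1-\sum_i\frac{\partial f_0}{\partial a_{A_i}}\,d\theta_{A_i}.$$
The coefficient of $\hbar^0$ in $D_jf=0$ says
$$\partial f_0/\partial t_j+\varrho(\xi_j)=0.\tag{2}$$
Thus $\varrho(\xi_1)$ is constant on the fibre, and the Lie derivative of $\varrho$ along $\xi_1$ vanishes. The coefficients of $\varrho$ in an invariant coframe are therefore constant. So $\varrho$ is a linear combination of the forms $d\theta_B-\tau\,d\theta_A$.

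The independence in (H2) forces this combination to be zero, and then $\partial f_0/\partial a_A=0$. By (2), $f_0\in\mathbb C$. Subtracting $f_0$, dividing by $\hbar$ and repeating proves the claim.

In particular, a first integral in $F$ has zero differential. This is condition (1) of Lemma 2.1.

**Step 3: tensors.** By (H1) and Step 1, the forms $dV_{A_i},dV_{B_i}$ restrict to a horizontal basis of $\mathcal T^*\otimes\hat{\mathcal E}$.

Analytic continuation along loops in $M_0$ acts on $\hat{\mathcal E}$ coefficientwise, fixing $F$ and $\mathbb C((\hbar))$. Since $h$ has connected fibres, it acts on the $dV_\gamma$ through the whole group $\Gamma$.

By Step 2, a differential submodule of $\operatorname{Sym}^j\mathcal T^*$ is spanned over $\hat{\mathcal E}$ by a subspace of $\operatorname{Sym}^jH\otimes\mathbb C((\hbar))$. This subspace is $\Gamma$-stable, so by (H4) it is zero or everything. This is condition (2).

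Likewise $\omega$ has constant, $\Gamma$-invariant coefficients in this basis, so
$$\omega=c(\hbar)\sum_i dV_{A_i}\wedge dV_{B_i},\qquad c\in\mathbb C((\hbar))^\times.\tag{3}$$

**Step 4: affine connections.** Suppose $\nabla$ is an invariant rational torsion-free connection on the fibres. Each $\nabla dV_\gamma$ is a horizontal symmetric tensor. So $\gamma\mapsto\nabla dV_\gamma$ defines a $\Gamma$-equivariant map $H\to\operatorname{Sym}^2H\otimes\mathbb C((\hbar))$. By (H4) this map is zero, that is, $\nabla dV_\gamma=0$.

Choose $U$ so that near $U$ our coordinates are étale, and the coefficients of $\omega$ and $\nabla$ have poles only along $\hbar=0$. Take $\phi$ as in (H5). Then $\partial_s^2V_\gamma=dV_\gamma(\nabla_s\partial_s\phi)$, and (3) gives
$$\omega(\partial_s\phi,\nabla_s\partial_s\phi)=c(\hbar)W .$$
The left side is a meromorphic germ at $(0,0)$, contradicting (H5). This is condition (3), and Lemma 2.1 applies. ∎

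## 4. Voros periods of the JMU system

In §§4–6 we assume the hypotheses of Theorem A.

### 4.1. The family

Put $e=d-2$, $\delta=\prod(z-c_i)^{k_i}$, $L=\hbar\mathcal A$ and $N=\delta L$. We now let $t=(c_i,Q_i)$ record the irregular parts of $L$, so that those of $\mathcal A$ are $Q_i/\hbar$.

The matrix $N$ is polynomial of degree at most $e$. Its characteristic polynomial $P=\det(y-N)$ defines the spectral curve $C$ in the total space $Y$ of $\mathcal O_{\mathbb P^1}(e)$. This curve is connected, of arithmetic genus $g$. We write $\lambda=y/\delta$ for the eigenvalue of $L$.

Call $N$ *regular* if at each point of $\mathbb P^1$ it has one Jordan block per eigenvalue. This is automatic if $C$ is smooth. For regular $N$, the conditions on polar parts read
$$P\equiv\det\Bigl(y-\delta\,Q_i'-\frac{\hbar\,\delta\,\Lambda_i}{z-c_i}\Bigr)\pmod{(z-c_i)^{k_i}}.\tag{4}$$
These make sense at $\hbar=0$. Their solutions form an affine bundle over $T\times\mathbb A^1$:
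$$P=P^0+\delta u,\qquad u\in\mathcal U=\Bigl\{\sum_{i=2}^nu_i(z)y^{n-i}:\ \deg u_i\le(i-1)e-2\Bigr\},\qquad\dim\mathcal U=g.$$

Set $\hbar=0$. Over a multiple pole, $P$ has distinct roots, so $C$ is smooth there. Over a simple pole, $P(c_i,y)=y^n$, and $C$ is singular there exactly on an affine hyperplane
$$\Delta_i=\{u_n(c_i)=\text{const}\}\subset\mathcal U.$$
Elsewhere the linear system has no base points. By Bertini's theorem, the general $C$ is smooth.

By the spectral correspondence [Be, BNR], conjugacy classes of regular $N$ with spectral curve $C$ correspond to line bundles on $C$ without cohomology. The map $N\mapsto P$ is smooth at regular matrices, because deformations of line bundles on curves are unobstructed.

Let $\mathcal M$ be the moduli space of triples $(t,\hbar,N)$ satisfying (4) with $C$ smooth. It is open in a relative Picard variety. Let $S$ be the variety of pairs $(t,P)$ with $\hbar=0$ and $C$ smooth, and let $h$ send $N$ to $P$. These are data as in §3, with $H=H_1(C,\mathbb Q)$.

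### 4.2. Proof of (H1)

We use the standard formal splitting lemma.

**Lemma 4.1.** *Let $R$ be a commutative ring with a derivation $\partial$, and let $L=\sum\hbar^kL_k$ be a matrix over $R[[\hbar]]$. Factor the characteristic polynomial of $L_0$ into pairwise comaximal monic factors. Each corresponding spectral projector lifts uniquely to an idempotent $\Pi$ with $\hbar\,\partial\Pi=[L,\Pi]$, and these lifts are mutually orthogonal.*

*Proof.* The operator $\operatorname{ad}L_0$ is invertible on off-diagonal blocks. So successive conjugations by $1+\hbar^kZ_k$, with $Z_k$ off-diagonal, make $\hbar\partial-L$ block diagonal. This gives existence and orthogonality.

For uniqueness, consider the first nonzero coefficient of the difference of two lifts. It is off-diagonal with respect to the projector, by idempotence, and it commutes with $L_0$. Hence it vanishes. ∎

Choose a matrix representative $L$ étale locally on $\mathcal M$, and expand it in $\hbar$. Lemma 4.1 gives a rank one projector $\Pi$ whose coefficients are rational functions on the spectral curve $C$ of $L_0$.

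Fix a general constant covector $\ell$. Write $\Pi=vw$, with $v$ a column vector, $w$ a row vector, $wv=1$ and $\ell(v)=1$. Then
$$Lv-\hbar v'=\alpha v,\qquad wL+\hbar w'=\alpha w,\qquad\alpha=wLv-\hbar\,wv'=\lambda+\hbar\alpha_1+\cdots.$$
Define
$$V_\gamma=\oint_\gamma\alpha\,dz .$$
Up to additive constants, $V_\gamma$ is independent of the choice of generator $v$, of trivialisation and of coordinate. By uniqueness in Lemma 4.1, its formation commutes with holomorphic changes of parameters, including those depending on $\hbar$.

For any variation of $L$ at fixed $z$ and $\hbar$, and any matrix $Z(z)$, direct calculation gives
$$\dot\alpha=\operatorname{tr}(\Pi\dot L)-\hbar(w\dot v)',\qquad\operatorname{tr}\bigl(\Pi(\hbar Z'+[Z,L])\bigr)=\hbar\,\operatorname{tr}(\Pi Z)'.\tag{5}$$
Thus $\dot V_\gamma=\oint_\gamma\operatorname{tr}(\Pi\dot L)\,dz$. Along a leaf, $\dot L=\hbar\Omega'+[\Omega,L]$ by (1). The integrand is then exact, so $V_\gamma$ is a first integral.

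We next show that $\operatorname{tr}(\Pi\dot L)\,dz$ has no residues. It suffices to treat variations with $t$ fixed. Let $p\in C$ lie over $z_0$, and let $\Pi_p$ be the sum of the branches of $\Pi$ through $p$. The residue at $p$ equals the residue of $\operatorname{tr}(\Pi_p\dot L)\,dz$ at $z_0$.

By Lemma 4.1, $\Pi_p$ is holomorphic at $z_0$; at a pole, apply the lemma to $N$ and the derivation $\delta\partial_z$. This settles the case where $z_0$ is not a pole. At a pole, $\dot L=[Z,L]+(\text{holomorphic})$ with $Z$ holomorphic, since the polar part stays in a fixed orbit. Then $\operatorname{tr}(\Pi_p[Z,L])=\hbar\operatorname{tr}(\Pi_p'Z)$ is holomorphic too.

So the coefficients of $\operatorname{tr}(\Pi\dot L)\,dz$ are differentials of the second kind, depending algebraically on the parameters. By (5), their de Rham classes do not depend on the matrix representative. They define the forms $\eta_k$. These are regular wherever $(t,\zeta,\hbar)$ are coordinates, because their periods are holomorphic there. This proves (H1).

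### 4.3. Proof of (H2)

We have $a_\gamma=\oint_\gamma\lambda\,dz$. The variation of $\lambda\,dz$ in the direction $u\in\mathcal U$ is
$$\partial_u\lambda\,dz=-u\,dz/P_y .$$
By adjunction these are exactly the holomorphic differentials on $C$. Hence $(t,a_A)$ are coordinates on $S$, and $\tau$ is the period matrix of $C$.

Next,
$$\alpha_1\,dz=w_0L_1v_0\,dz-w_0\,dv_0 .$$
Let $\mathcal D$ be the polar divisor of $v_0$, so that the eigenline bundle is $\mathcal O(-\mathcal D)$. We compare two points of the same fibre of $h$, marking the second with a tilde.

The first term equals $-\partial_\hbar P\,dz/(\delta P_y)$. By (4), the two values of $\partial_\hbar P$ differ by an element of $\delta\,\mathcal U$. So the first terms differ by a holomorphic differential.

For the second term, regularity gives locally $\tilde N_0=GN_0G^{-1}$ with $G(z)$ holomorphic and invertible. Then $\tilde v_0=fGv_0$, where $f$ has local divisor $\mathcal D-\tilde{\mathcal D}$, and
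$$\tilde w_0\,d\tilde v_0-w_0\,dv_0=d\log f+\operatorname{tr}(\Pi_0G^{-1}G')\,dz .$$
The last summand is holomorphic, since $\Pi_0\,dz=\operatorname{adj}(y-N_0)\,dz/P_y$ and $C$ is smooth.

Therefore $(\tilde\alpha_1-\alpha_1)\,dz$ has only simple poles, with residue divisor $\tilde{\mathcal D}-\mathcal D$. Riemann's reciprocity law gives, on the fibre,
$$\theta_B-\tau\theta_A=2\pi i\,\mathrm{AJ}(\mathcal D)+\text{const},\tag{6}$$
where $\mathrm{AJ}$ is the Abel–Jacobi map. This proves the assertion about invariant forms.

Since the residues are integers, the monodromy of $\theta_A$ and $\theta_B$ on the fibre lies in $2\pi i\,\mathbb Z^g$. By (6), along a loop representing the lattice vector $p+\tau q$, the pair $(\theta_A,\theta_B)$ changes by $2\pi i(-q,p)$. So the $2g$ forms $d\theta_A,d\theta_B$ have independent periods. This proves (H2).

### 4.4. Proof of (H3)

Suppose $\kappa$ vanishes in some direction on $T$. Lift that direction to $S$ with $a_A$ fixed. Then all periods of $\dot\lambda\,dz$ vanish, so $\dot\lambda\,dz=df$ with $f$ rational on $C$. Away from the poles $c_i$, this form is holomorphic.

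Suppose some $k_i\ge2$. Vary only the coefficient of $(z-c_i)^{-1}$ in one entry of $Q_i$. Then $f$ has a single simple pole, which is impossible since $g\ge1$.

Suppose instead that all poles are simple. Near $c_i$, the function $\tilde y=(z-c_i)\lambda$ satisfies an equation $\tilde y^n+(z-c_i)(\cdots)=0$. Its variation at fixed $z-c_i$ shows that $\dot\lambda\,dz+\dot c_i\,d\lambda$ is holomorphic over $c_i$. Hence so is $f+\dot c_i\lambda$. The residue theorem for $f\,\partial_u\lambda\,dz$ gives
$$0=\sum_i\dot c_i\operatorname{Res}_{c_i}\tfrac12\partial_u(\operatorname{tr}L_0^2)\,dz=-\sum_i\dot c_i\,\frac{u_2(c_i)}{\delta'(c_i)}$$
for all $u_2$ of degree at most $m-4$. These $m-3$ independent conditions say that $(\dot c_i)$ is an infinitesimal Möbius transformation.

This proves (H3), also over the subvarieties allowed in Theorem A.

## 5. Monodromy and nodal spectral curves

Fix $t$ and set $\hbar=0$. We consider two types of node on a spectral curve:

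- **Type I:** the node does not lie over a pole, and $P_{yy}\ne0$ there.
- **Type II:** $n=2$ and the node lies over a simple pole.

Call a spectral curve *good* if its only singularity is one such node, or if $g=1$ and it is a cycle of two rational curves with two nodes of type I.

A spectral curve whose only singularity is one node is irreducible. Indeed, subcurves of degrees $r$ and $n-r$ would have intersection number $r(n-r)e\ge2$.

**Proposition 5.1.** *For general $t$, and for every $t$ if $g\ge2$, the family $\{P^0+\delta u=0\}_{u\in\mathcal U}$ contains a good curve and has Zariski dense monodromy in $Sp_{2g}$. In particular (H4) holds.*

We use two standard facts.

*Duality* [GKZ, Chapter 1]. The dual variety of a smooth irreducible locally closed subvariety $Z\subset\mathbb P^r$ of positive dimension is irreducible and is not a hyperplane. If it is a hypersurface, a general tangent hyperplane section of $Z$ has exactly one singular point, an ordinary double point. It is a hypersurface when $Z$ is a curve not contained in a line.

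*Transvections* [D, Lemme 5.11]. A subgroup of $Sp_{2g}(\mathbb C)$ that is generated by transvections and acts irreducibly is Zariski dense.

*Proof.* **Case $g=1$.** For $n=2$, apply a Möbius transformation and subtract the trace from $L$. The families then take the following forms, with $t$ the remaining time.

| Pole orders | $\lambda^2$ | Good member |
|---|---|---|
| $4$ | $(z^2+t)^2+u$ | $u=-t^2$ |
| $3,1$ | $(z+t)^2+u/z$ | $u=4t^3/27$ |
| $2,1,1$ | $t^2+u/(z(z-1))$ | $u=t^2/4$ |
| $2,2$ | $t^2(1+z^{-4})+u/z^2$ | $u=-2t^2$ (two nodes) |

The only other case is $(3;3)$. With the pole at infinity, the family is $X_1X_2X_3+u=0$, where $X_j=\lambda-l_j(z)$ and the $l_j$ are general affine functions. There is a relation $\sum b_jX_j=1$ with $\sum b_j=0$. One member has a single node, at $X_j=1/(3b_j)$. There the second $\lambda$-derivative is $\frac23\sum b_j^{-1}$, which is nonzero in general.

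In all five cases the $j$-invariant is nonconstant, so the monodromy has finite index in $SL_2(\mathbb Z)$.

**Case $n=2$, $d\ge5$.** Let $\delta_1$ be the product of the $z-c_i$ over the simple poles. After completing the square, the curves are
$$y^2=\delta_1f,\qquad f=f^0-(\delta/\delta_1)\,u,\qquad\deg u\le d-4 .$$
We regard $f$ as a binary form. Since $d-4\ge1$, these forms embed the complement of the multiple poles in a projective space.

The discriminant consists of the distinct hyperplanes $\Delta_i$ and, if $\deg f\ge2$, the dual variety of this curve. At a general point of each component exactly two branch points collide, and the curve is good. So the monodromy group is generated by Picard–Lefschetz transvections.

The variety of triples consisting of $u$ and two distinct roots of $f$ is irreducible, because $u$ can take any values at two points. So monodromy permutes the roots doubly transitively. Hence every pair of roots, and every pair consisting of a root and a simple pole, supports a vanishing cycle.

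These pairs form a connected graph on the branch points. In hyperelliptic homology modulo $2$ they therefore span, and two pairs sharing exactly one point have odd intersection. Thus the vanishing cycles span $H$, and any two are joined by a chain with nonzero successive intersections.

A nonzero invariant subspace is not orthogonal to some vanishing cycle. It therefore contains that cycle, and then all of them. So the action is irreducible.

**Case $n\ge3$, $g\ge2$.** Here $(n-2)e\ge2$, so the sections $u_n+u_{n-1}y$ embed $Y$ in a projective space. Let $Y^\circ$ be the complement of the fibres over the poles. Adding the section $P^0/\delta$ exhibits our curves as hyperplane sections of $Y^\circ$. Let $\Delta_0$ be the dual variety.

If $\Delta_0$ is a hypersurface, its general member has exactly one node, and this node is of type I. Indeed, at a general point of $Y^\circ$ we can produce a singular member using only $u_n$ and $u_{n-1}$, and then $P_{yy}=P^0_{yy}\ne0$.

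A general member of a hyperplane $\Delta_i$ also has exactly one node. At $(c_i,0)$ its equation contains the monomial $(z-c_i)y$ but not $y^2$. So the monodromy group is generated by transvections.

Let $H'\subset H$ be the span of the vanishing cycles of $\Delta_0$, with $H'=0$ if $\Delta_0$ is not a hypersurface. The action on $H/H'$ factors through the fundamental group of the complement of the hyperplanes $\Delta_i$.

This group is abelian. If $(n-1)e\ge4$, any three of the linear forms $u_n(c_i)$ are independent. A general plane section is then an arrangement of lines in general position, and Zariski's theorem applies. Otherwise $(n,d)=(4,3)$, and there is at most one simple pole.

So the monodromy acts on $H/H'$ by commuting unipotent operators. If $H/H'\ne0$, it follows that $H^1(C,\mathbb Q)$ has a nonzero invariant vector. But the total space of the family of curves is rational, as one sees by solving for the constant term of $u$. This contradicts the global invariant cycle theorem.

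Hence $H'=H$. In particular $\Delta_0$ is a hypersurface, and a good curve exists. Since $\Delta_0$ is irreducible, its vanishing cycles are conjugate up to sign. They span $H$, so the action is irreducible as before. ∎

## 6. Non-rationality at a node

### 6.1. A local calculation

Let $\nu\in\mathbb C$ and
$$q=\frac{\nu\hbar^2}{x^2}+\sum_{k\ge0}\hbar^kq_k(x,s),\qquad q_0=\bigl(x^2-\mu(s)\bigr)E(x,s).\tag{7}$$
Here the $q_k$ are holomorphic on a fixed bidisc, $E$ is nowhere zero, $E(0,0)=1$, and $\mu(s)=s+O(s^2)$.

Let $\alpha=\sum\hbar^k\alpha_k$ solve $\alpha^2+\hbar\,\partial_x\alpha=q$ on the curve $\alpha_0^2=q_0$. Let $\beta$ be the path that starts at a fixed small $x>0$ on the sheet $\alpha_0\approx-x$, goes once around the branch point near $\sqrt s$, and returns on the other sheet. Put $I_k(s)=\int_\beta\alpha_k\,dx$.

**Lemma 6.1.** *As $s\to0^+$, for $j=0,1,2$,*
$$I_0^{(j)},\ I_1^{(j)}=O(s^{-j}|\log s|),\qquad I_k^{(j)}=O(s^{1-k-j})\quad(k\ge2).$$
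*For $k\ge2$ the limit $f_k=\lim s^{k+1}I_k''(s)$ exists. The series $\sum_{k\ge2}f_k\epsilon^k$ is not rational, and neither is a sum of two series of this kind.*

*Proof.* Put $s=\rho^2$, $x=\rho X$, $\hbar=\rho^2\epsilon$ and $\alpha=\rho\tilde\alpha$. Then
$$\tilde\alpha^2+\epsilon\,\partial_X\tilde\alpha=\sum_k\epsilon^k\tilde q_k,$$
where $\tilde q_k=\rho^{2k-2}q_k(\rho X,\rho^2)$, with $\nu/X^2$ added when $k=2$.

Keep $\beta$ at a fixed distance from $X=0,\pm1$, and let $s$ lie in a narrow sector around the positive axis. Near $\beta$ we have uniformly $|\tilde\alpha_0|\asymp|X|$ and $\tilde q_k=O(|X|^{2-2k})$, since $\rho X$ is bounded. Apply the recursion
$$2\tilde\alpha_0\tilde\alpha_k=\tilde q_k-\partial_X\tilde\alpha_{k-1}-\sum_{0<j<k}\tilde\alpha_j\tilde\alpha_{k-j}$$
and Cauchy's estimates on discs of radius proportional to $|X|$. This gives $\tilde\alpha_k=O(|X|^{1-2k})$.

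Now $I_k=s^{1-k}\int_\beta\tilde\alpha_k\,dX$. Hence $I_0,I_1=O(|\log s|)$. For $k\ge2$, dominated convergence shows that $s^{k-1}I_k$ tends to the corresponding integral for the model
$$q=x^2-\sigma+\nu\hbar^2/x^2,\qquad\sigma=s-b\hbar,\quad b=q_1(0,0),$$
taken at $s=1$ with both ends of $\beta$ at infinity. These statements hold in a sector, so they may be differentiated. This proves the estimates and the existence of $f_k$.

From now on $\alpha=\alpha(x,\sigma,\hbar)$ refers to the model. Put
$$\Phi(\sigma)=\int_\beta\partial_\sigma^2\alpha\,dx .$$
Every coefficient of this series is a convergent integral. By homogeneity, the coefficient of $\hbar^k$ in $\Phi(s-b\hbar)$ is a multiple of $s^{-k-1}$, and equals $f_ks^{-k-1}$ for $k\ge2$.

We derive a difference equation by the ladder-operator method, as Takei [T] did for the Weber equation. The operators
$$\mathsf H=-\hbar^2\partial_x^2+x^2+\nu\hbar^2/x^2,\qquad\mathsf K=\hbar x\partial_x+\tfrac12\hbar-x^2+\tfrac12\mathsf H$$
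satisfy $[\mathsf H,\mathsf K]=4\hbar\mathsf K$. Apply $\mathsf K$ to the formal eigenfunction $\exp(\hbar^{-1}\int\alpha\,dx)$. Uniqueness of the Riccati solution with given leading term gives
$$\alpha(\sigma+4\hbar)=\alpha(\sigma)+\hbar\,\partial_x\log\chi,\qquad\chi=x\alpha-x^2+\tfrac12(\sigma+\hbar).\tag{8}$$
The leading term of $\chi$ is $-\frac12(\alpha_0-x)^2$, which has no finite zeros.

At the initial end of $\beta$, $\chi=-2x^2(1+O(x^{-2}))$. At the final end, the Riccati equation gives
$$\alpha=x-\frac{\sigma+\hbar}{2x}-\frac{p(\sigma)}{8x^3}+\cdots,\qquad p(\sigma)=(\sigma+\hbar)(\sigma+3\hbar)-4\nu\hbar^2 .$$
So there $\chi=-\frac18p(\sigma)x^{-2}(1+O(x^{-2}))$. Differentiating (8) twice in $\sigma$ and integrating along $\beta$, we obtain
$$\Phi(\sigma+4\hbar)-\Phi(\sigma)=\hbar\,\partial_\sigma^2\log p(\sigma).\tag{9}$$

If $\sum f_k\epsilon^k$ were rational, $\Phi(s-b\hbar)$ would be a homogeneous rational function of $(s,\hbar)$. Set $\hbar=1$ and expand (9) in partial fractions. On the left, the coefficients of the double poles sum to zero. On the right, they sum to $-2$. This is a contradiction.

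For a sum of two series, add the two equations (9). The sum on the right becomes $-4$, and the same contradiction follows. ∎

### 6.2. Proof of (H5)

Given $U$, choose a general $t$ and a good curve $C_*$. It carries a line bundle without cohomology: a general one of degree $g-1$ if $C_*$ is irreducible, and a nontrivial one of multidegree $(0,0)$ otherwise. Let $N_*$ be a corresponding regular matrix.

The map $N\mapsto P$ is smooth at $N_*$. So there is a holomorphic family $N(z;s,\hbar)$ through $N_*$ satisfying (4), such that:

- $N(z;s,0)$ represents a point of $U$ for small $s\ne0$;
- $\partial_sP|_{s=\hbar=0}=\delta u$, with $u$ nonzero at the nodes.

This defines $\phi$. Choose $\ell$ nonzero on the eigenvector of $N_*$ at each node. We reduce the system near a node to (7).

*Type I.* Lemma 4.1 splits off a rank two subsystem, with coefficients holomorphic in $(z,s)$. By regularity, $\ell$ is a cyclic covector for it. So $\psi=\ell(\Psi)$ satisfies a second order equation with holomorphic coefficients.

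Removing the first order term gives $\hbar^2\psi''=q\psi$, with $4q_0=(\lambda_1-\lambda_2)^2$. Weierstrass preparation and an affine change of variable give (7), with $\nu=0$ and $\mu'(0)\ne0$.

*Type II.* Put the pole at $z=0$, and make the same reduction with the operator $\hbar z\partial_z$. We get
$$(\hbar z\partial_z)^2\psi=(\hbar^2\vartheta^2+z\,r)\,\psi .$$
Here $2\vartheta$ is the difference of the entries of $\Lambda_i$, the coefficients of $r$ are holomorphic, and $r|_{\hbar=0}$ has a simple zero passing through $z=0$ with nonzero speed.

Substitute $z=x^2$ and multiply $\psi$ by $x^{1/2}$. After rescaling $x$, this gives (7) with $\nu=4\vartheta^2-\frac14$ and $\mu'(0)\ne0$.

In both cases, these transformations change $\alpha\,dz$ by a form whose integral along $\beta$ is zero.

Choose a symplectic basis in which $A_1$ is the vanishing cycle, $B_1$ crosses each neck once, and the other cycles avoid the necks. The substitution $x\mapsto ix$ preserves the form of (7) and exchanges the labels of the sheets. So we may assume that $A_1$ is the positively oriented boundary circle on the sheet $\alpha_0\approx x$ at each node. Then
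$$\partial_sa_{A_1}(0)=-\pi i\,\mu'(0)$$
in type I, and half of this in type II.

When there are two nodes, $\mu'(0)$ is therefore the same at both. Also, since $A_1\cdot B_1=1$, the cycle $B_1$ runs along $\beta$ in the same direction at both. Rescale $s$ so that $\mu'(0)=1$.

All periods other than $V_{B_1}$ can be computed away from the nodes, so their coefficients are holomorphic at $s=0$. The same holds for the part of $V_{B_1}$ outside the necks. Thus
$$V_{B_1}=\pm\sum_{\text{nodes}}\sum_k\hbar^kI_k(s)+(\text{a series with holomorphic coefficients}).$$
Write $W=\sum\hbar^kW_k(s)$. By Lemma 6.1, $W_0$ and $W_1$ are $O(s^{-2}|\log s|)$, and
$$\lim_{s\to0^+}s^{k+1}W_k=w_k:=\pm\,\partial_sa_{A_1}(0)\sum_{\text{nodes}}f_k\qquad(k\ge2).\tag{10}$$
The series $\sum_{k\ge2}w_k\epsilon^k$ is not rational.

Suppose $c(\hbar)W=\sum\hbar^k\tilde W_k(s)$ were the expansion of a meromorphic germ. We may assume $c=1+O(\hbar)$. Each $\tilde W_k$ is then meromorphic at $s=0$, and satisfies (10) for $k\ge2$. Hence
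$$\Xi(s,\epsilon)=s\sum_{k\ge2}\tilde W_k(s)(s\epsilon)^k\in\mathbb C[[s,\epsilon]],\qquad\Xi(0,\epsilon)=\sum_{k\ge2}w_k\epsilon^k .$$
Write $\sum_{k\ge2}\hbar^k\tilde W_k=g_1/g_2$ with $g_1,g_2\in\mathbb C\{s,\hbar\}$. Then
$$g_2(s,s\epsilon)\,\Xi(s,\epsilon)=s\,g_1(s,s\epsilon).$$
Comparing the lowest powers of $s$ expresses $\Xi(0,\epsilon)$ as a quotient of polynomials. This contradiction proves (H5).

Theorem 3.1 now gives Theorem A. For its last assertion, note that when all poles are simple we have $g\ge2$, and the rescaling by $\hbar$ acts trivially on $T$. So §4.4 and Proposition 5.1 apply over the given subvariety. ∎

## 7. Proof of Theorem B

The isomonodromy connection is algebraic [S1, §8] and preserves the Atiyah–Bott–Goldman form. Let $\mathcal M$ be Simpson's relative moduli space of stable $\hbar$-connections with trivial determinant [S2]. It is smooth over $T\times\mathbb A^1$, since the trace-free obstruction group vanishes at stable points.

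Let $h$ be the Hitchin map, restricted to smooth spectral curves $C\to X_t$. Its fibres are torsors under Prym varieties [BNR], and
$$H=\ker\bigl(H_1(C,\mathbb Q)\to H_1(X_t,\mathbb Q)\bigr).$$

**(H1).** Choose a rational coordinate $z$ and a rational trivialisation of the bundle, and define $V_\gamma$ as in §4.2. An infinitesimal isomonodromic deformation is a flat algebraic extension of the connection. It therefore has the form $\dot L=\hbar\Omega'+[\Omega,L]$ with $\Omega$ rational, and (5) applies.

A residue of $\operatorname{tr}(\Pi\dot L)\,dz$ is, up to the factor $2\pi i$, the variation of $V_\gamma$ for a small loop $\gamma$. So it can be computed in a holomorphic coordinate and trivialisation on a disc, where it vanishes as in §4.2.

**(H2).** At fixed $t$, the variations of the tautological form $\lambda\,dz$ are exactly the trace-free holomorphic differentials on $C$. So $(t,a_A)$ are coordinates.

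In a holomorphic trivialisation, $w_0L_1v_0\,dz=\operatorname{tr}(\Pi_0L_1)\,dz$ is holomorphic. The comparison in §4.3 therefore applies, with $\mathcal D=-\operatorname{div}v_0$. In invariant terms, it says that $d\theta_\gamma$ has periods $\pm2\pi i\langle\gamma,\cdot\rangle$, and that it is translation invariant when $\gamma\in H_1(C,\mathbb C)$ annihilates the holomorphic differentials. The intersection form is nondegenerate on $H$, so (H2) follows.

**(H3).** Suppose $\kappa$ vanishes in some direction on $T$, and lift that direction with $a_A$ fixed. Since $\lambda\,dz$ is trace-free, its Gauss–Manin derivative is then zero.

The image of this derivative in $H^1(C,\mathcal O)$ is the contraction of $\lambda\,dz$ with the Kodaira–Spencer class of $X$. Pairing it with a variation $\partial_u\lambda\,dz$ gives the pairing of the Kodaira–Spencer class with $\frac12\partial_u(\operatorname{tr}L_0^2)\,dz^2$. The latter is an arbitrary holomorphic quadratic differential. So the Kodaira–Spencer class vanishes in that direction. Non-isotriviality gives (H3).

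**(H4).** Baraglia [Ba] proved that, for a fixed curve, the monodromy of the $SL_n$ Hitchin fibration is generated by transvections in a set of cycles which spans $H$ and forms a single orbit. The action is thus irreducible, and Zariski dense by the transvection lemma of §5.

**(H5).** There is a spectral curve with a single node, of type I.

- For $n\ge3$, the sections $u_n+u_{n-1}y$, with $u_j$ a holomorphic $j$-differential, embed $T^*X_t$. The dual variety is a hypersurface because the monodromy is nontrivial. The duality argument of §5 applies.
- For $n=2$, take a quadratic differential with one double zero and all other zeros simple. In genus at least $3$ it exists by duality for the bicanonical embedding. In genus $2$, multiply a one-form vanishing at a Weierstrass point by a general one-form.

This spectral curve is integral. A line bundle on it whose direct image has trivial determinant gives a stable Higgs bundle with regular Higgs field, at which $h$ is a submersion. So the family of §6.2 exists in $\mathcal M$, and the type I argument there applies unchanged. ∎

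## 8. Proof of Theorem C

Let $x$ be a generic solution with values in a differential field $E$, and identify $K(x)$ with $F$. The derivations act on the completed local ring of $M_E$ at $x$. Call a formal subvariety at $x$ *invariant* if its ideal is stable under them. The use of jets below is in the spirit of Pillay–Ziegler [PZ].

**Lemma 8.1.** *Let $Z$ be an invariant smooth formal subvariety at $x$, of dimension $r$ with $0<r<2g$. Then its Taylor coefficients generate a field of infinite transcendence degree over $F$.*

*Proof.* Let $J_k$ be the variety of $k$-jets of $r$-dimensional submanifolds at $0\in\mathbb C^{2g}$. The $k$-jet of $Z$ is a horizontal point of $R_k\times^{G_k}J_k$. Let $Z_k$ be its Zariski closure over $F$; it is invariant.

Over $\mathbb C(R_k)$ this bundle becomes constant. By maximality, the constants of $\mathbb C(R_k)$ are $\mathbb C$. So $Z_k$ becomes a subvariety of $J_k$ defined over $\mathbb C$. This subvariety is $G_k$-stable, since $Z_k$ is defined over $F$.

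Every $G_k$-orbit in $J_k$ has dimension at least $k$. To see this, given a submanifold, choose a linear function $l$ that is nonzero on its tangent space, and whose Hamiltonian vector $\xi_l$ is not tangent to it. The Hamiltonian fields $l^j\xi_l$, for $1\le j\le k$, have normal components vanishing to the distinct orders $j$. So they give independent tangent vectors to the orbit.

Thus $\dim Z_k\ge k$ for every $k$. ∎

*Proof of (1).* The locus of $x$ over $K'$ is invariant, and is smooth at $x$. It is defined by finitely many equations, so its Taylor coefficients at $x$ lie in a finitely generated extension of $F$. By Lemma 8.1 its dimension is $0$ or $2g$.

*Proof of (2).* Consider one step $K_0\subset K_1$ of the tower, and suppose $x$ has transcendence degree $2g$ over $K_0$. If $\operatorname{trdeg}K_1/K_0<2g$, then $x$ is not algebraic over $K_1$, and (1) applies.

If $K_1/K_0$ is strongly normal, take a copy $K_1'$ of $K_1$ that is algebraically independent from $K_1(x)$ over $K_0$. Then $x$ has transcendence degree $2g$ over $K_1'$. By strong normality, $K_1K_1'$ is generated over $K_1'$ by finitely many constants. Adjoining one constant is a step of transcendence degree at most $1<2g$. So $x$ has transcendence degree $2g$ over $K_1K_1'$, and hence over $K_1$.

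*Proof of (3).* Suppose not, and let $x_1,\dots,x_r$ be a minimal dependent family. Then $r\ge3$. By (1), each $x_i$ is algebraic over the others. So the locus $Z\subset M_K^r$ of the tuple is étale, at that point, over any $r-1$ of the factors.

Adjoin to $K(x_1,\dots,x_r)$ a nonzero solution $w$ of the variational equation at $x_2$. The resulting differential field $E$ is finitely generated over $K$.

For $y$ in the formal neighbourhood of $x_1$, there is a unique $y_r$ near $x_r$ with $(y,x_2,\dots,x_{r-1},y_r)\in Z$. There is then a unique vector $v(y)$ such that $(v(y),w,0,\dots,0)$ is tangent to $Z$ at that point.

The formal vector field $v$ is defined over $E$. It is invariant, because it is uniquely determined by invariant data. Also $v(x_1)\ne0$, because the projection omitting the second factor is étale. The integral curve of $v$ through $x_1$ is therefore an invariant smooth formal curve defined over $E$. This contradicts Lemma 8.1. ∎
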